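\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{eg}[thm]{Example}
\newtheorem*{Remark}{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\ph}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\si}{\sigma}
\newcommand{\lm}{\lambda}
\newcommand{\Gm}{\Gamma}
\newcommand{\bs}{\backslash}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cC}{\mathcal C}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dep}{dep}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}

\title{On the $L^p$ spectrum of locally symmetric spaces}
\author{Claude}
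\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the $L^p$ spectrum of the Laplacian on quotients of
symmetric spaces of noncompact type by lattices, in every rank and
for all $p\in[1,\infty]$. It consists of the $L^2$ eigenvalues and of
one parabolic region for each class of proper rational parabolic
subgroups. Differential forms are covered as well. The proof rests on
a variant of the $p$-independence theorem for subexponential growth
in which the volume of unit balls may decay exponentially. We also
extend the theorem of Davies, Simon and Taylor to geometrically
finite manifolds that have both cusps and infinite volume.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{DST} Davies, Simon and Taylor computed the $L^p$ spectrum of
the Laplacian on a noncompact geometrically finite hyperbolic manifold
which has finite volume or no cusps. It is a parabolic region
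depending on $p$, together with finitely many eigenvalues. Their
theorem leaves open what happens on other locally symmetric spaces,
and what happens when cusps and infinite volume occur together.
Taylor \cite{Ta} treated symmetric spaces of any rank, see also
Lohou\'e/Rychener \cite{LR}, and gave upper bounds for the spectrum of
their quotients. For arithmetic quotients, Weber \cite{We} and
Ji/Weber \cite{JW1,JW2} found parabolic regions inside the spectrum,
first in $\Q$-rank one and then in higher rank. These upper and lower
bounds meet for lattices in real rank one, but not in general. To our
knowledge the $L^p$ spectrum, $1<p<2$, has not been determined for any
irreducible lattice of $\Q$-rank at least two, not even for a
congruence subgroup of $SL_3(\Z)$. For forms on hyperbolic space see
Charalambous/Lu \cite{CL}.

In this paper we answer both questions. For a quotient of finite
volume we show that the $L^p$ spectrum consists of the $L^2$
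eigenvalues and of the regions
\[
\big\{|\rho_P|^2-z^2 \;\big|\; |\Re z|\le |\tfrac2p-1|\,|\rho_P|\big\},
\]
where $P$ runs through the proper rational parabolic subgroups and
$\rho_P$ is the half sum of the roots of $P$. For $1<p<2$ regions with
different $|\rho_P|$ are not nested. So, unlike in rank one, a single
parabola does not suffice. For geometrically finite quotients of rank
one spaces we show that the description of \cite{DST} needs no
assumption on the cusps.

Our starting point is the proof of $p$-independence for graphs by
Bauer/Hua/Keller \cite{BHK}, which follows Hempel/Voigt \cite{HV} and
Sturm \cite{St}; see \cite{BK} for a recent extension to Hodge
Laplacians. There, the resolvent is conjugated by $e^{\psi}$ with
$\psi$ Lipschitz, as in \cite{CT}. This gives exponential decay of its
kernel, and subexponential growth makes the decay summable. The growth
condition enters twice, see \cite[Lemma~3.1]{BHK}: it bounds the
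number of points in a ball, and it forces the measure to vary slowly.
A cusp violates only the second property. We keep the first one and
absorb the variation of the measure into a weight. The $L^p$ spectrum
then equals the spectrum of a non-selfadjoint operator on $L^2$.

This operator is analyzed by induction on the $\Q$-rank. The induction
is modeled on the geometric proof of the HVZ theorem for $N$-body
Hamiltonians \cite[Chapter~3]{CFKS}, and an index argument excludes
new eigenvalues. To fill in the parabolas we use the interpolation
argument for nested $L^p$ spaces from \cite[Section~5]{BHK}. Similar
weighted $L^2$ spaces are central in Franke's work \cite{Fr}, but we
do not need Eisenstein series.

Section~\ref{s:setup} fixes the notation and states the results, and
Section~\ref{s:pre} provides the tools. The passage from $L^p$ to
$L^2$ is carried out in Section~\ref{s:growth}. Finite volume is
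treated in Section~\ref{s:finite} and geometrically finite groups in
Section~\ref{s:gf}. In Section~\ref{s:shape} we describe the shape of
the spectrum and give examples.

\section{Set up and main results}\label{s:setup}

\subsection{Manifolds and Laplacians}
Let $M$ be a complete connected Riemannian manifold with Ricci
curvature bounded from below. Let $E$ be the complexification of a
real vector bundle with a metric and a metric connection, and let $V$
be a bounded smooth symmetric endomorphism of the real bundle. The
\emph{scalar case} is $E=M\times\C$, $V=0$. On the Sobolev space
$W=W^{1,2}(M,E)$, with $\|u\|_W^2=\|u\|_2^2+\|\nabla u\|_2^2$, the form
\[
Q(u,g)=\int_M\langle\nabla u,\nabla g\rangle+\langle Vu,g\rangle
\]
defines the selfadjoint operator $\Delta=\nabla^*\nabla+V$. We write
$\Lambda$ for the set of its eigenvalues.

The kernel of $e^{-s\Delta}$ is bounded in norm by $e^{s\|V\|_\infty}$
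times the scalar heat kernel, see \cite{Gu}. So there are consistent
semigroups on $L^p=L^p(M,E)$. Their generators are denoted by
$-\Delta_p$, $p<\infty$, and $\Delta_\infty$ is the dual of
$\Delta_1$. If $p^*$ is the exponent conjugate to $p$, then
$\si(\Delta_p)=\si(\Delta_{p^*})$. We therefore take $p\le2$ in all
proofs. We put
\[
\tau=|2/p-1|,\qquad
\cP_\tau(r)=\{r^2-z^2\mid z\in\C,\ |\Re z|\le\tau r\},\quad r\ge0 .
\]
The letter $C$ stands for varying constants, and $\asymp$ means
equality up to factors bounded from above and below.

\subsection{Covering growth and the volume weight}
We say that $M$ has \emph{subexponential covering growth} if for each
$\eps>0$ there is $C_\eps$ such that a $1$-separated subset of a ball
$B_r(x)$ has at most $C_\eps e^{\eps r}$ points, for all $x$ and $r$.

Let $v(x)=\vol B_1(x)$. By the Bishop-Gromov inequality $v$ is
bounded, $\vol B_{1/4}(x)\asymp v(x)$, and there is $c$ with
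\begin{equation}\label{e:BG}
v(x)\le Ce^{c\,d(x,y)}v(y),\qquad x,y\in M.
\end{equation}
Hence $\ph(x)=\frac12\inf_y\big(c\,d(x,y)-\log v(y)\big)$ is Lipschitz,
is bounded from below and satisfies $v\asymp e^{-2\ph}$. For
$t\in[-1,1]$ and $u,g\in W$ let
\[
Q_t(u,g)=\int_M\langle\nabla u+t\,d\ph\otimes u,\,
\nabla g-t\,d\ph\otimes g\rangle+\langle Vu,g\rangle .
\]
For compactly supported sections this is $Q(e^{t\ph}u,e^{-t\ph}g)$.
The form $Q_t$ is closed and sectorial. We denote the associated
operator on $L^2$ by $H_t$.

\subsection{Locally symmetric spaces}
Let $X=G/K$ be a symmetric space of noncompact type, where $G$ is the
identity component of the isometry group and the metric comes from a
multiple of the Killing form. Let $\Gm\subseteq G$ be discrete and
torsion free, and let $M=\Gm\bs X$. A real orthogonal representation
$\vartheta$ of $K$ defines a bundle $E$. Its sections are the functions
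$u$ on $\Gm\bs G$ with $u(gk)=\vartheta(k)^{-1}u(g)$. We let $\Delta$
be minus the Casimir operator, which has the form $\nabla^*\nabla+V$.
For trivial $\vartheta$ this is the scalar case. For the exterior
powers of the isotropy representation it is the Hodge Laplacian, by
Kuga's lemma \cite[Chapter~II]{BW}.

Suppose that $\Gm$ is a lattice. By Margulis' theorem \cite{Ma} it has
finite index in a product of lattices, each of which is arithmetic or
acts on a space of rank one. A parabolic subgroup $P\subseteq G$ with
unipotent radical $N_P$ is \emph{rational} if $\Gm\cap N_P$ is
cocompact in $N_P$. On arithmetic factors these are the parabolic
$\Q$-subgroups, and on factors of rank one the proper ones are the
stabilizers of the cusps. There are finitely many up to conjugation by
$\Gm$. We use the Langlands decomposition
\[
P=N_P\exp(\fa_P)L_P
\]
adapted to $K$, taken over $\Q$ on the arithmetic factors
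\cite[Section~III.1]{BJ}. Let $\rho_P\in\fa_P^*$ be half the sum of
the roots of $\fa_P$ in the Lie algebra $\mathfrak n_P$ of $N_P$,
counted with multiplicities.

The group $\Gm_P=\Gm\cap P$ lies in $N_PL_P$ and projects to a lattice
in $L_P$. The quotient of $X_P=L_P/(K\cap L_P)$ by this lattice is the
\emph{boundary component} $M_P$. It carries the bundle defined by the
restriction of $\vartheta$, and minus the Casimir operator of $L_P$
acts on its sections. We call this operator $\Delta^P$ and the set of
its $L^2$ eigenvalues $\Lambda_P$.

Now suppose instead that $X$ has rank one, and let $2\rho$ be its
volume entropy. Let $\Gm$ be non-elementary and let $\cC\subseteq X$ be
the convex hull of its limit set. The group is \emph{geometrically
finite} if there is an invariant, possibly empty, family of disjoint
horoballs such that
\[
\{x\in\cC\mid\dep(x)\le h\}
\]
is compact modulo $\Gm$ for every $h\ge 0$, where $\dep(x)$ is the
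distance from $x$ to the complement of the horoballs. See \cite{Bow}
for equivalent definitions.

\subsection{Main results}

\begin{thm}\label{t:finite}
Let $M=\Gm\bs X$ have finite volume. Then for all $p\in[1,\infty]$
\[
\si(\Delta_p)=\Lambda\cup\bigcup_{P\ne G}
\big(\Lambda_P+\cP_\tau(|\rho_P|)\big),
\]
where $P$ runs through the proper rational parabolic subgroups. In
the scalar case
\[
\si(\Delta_p)=\Lambda\cup\bigcup_{P\ne G}\cP_\tau(|\rho_P|).
\]
\end{thm}

\begin{Remark}
For $p=2$ the theorem is a known consequence of Langlands' spectral
decomposition. For functions on arithmetic quotients, lower bounds by
parabolic regions are the subject of \cite{We,JW1,JW2}. The main new
point is the inclusion $\subseteq$.
\end{Remark}

The second theorem concerns infinite volume.

\begin{thm}\label{t:gf}
Let $X$ have rank one, and let $\Gm$ be non-elementary and
geometrically finite with $\vol(\Gm\bs X)=\infty$. Then, in the scalar
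case, for all $p\in[1,\infty]$
\[
\si(\Delta_p)=\Lambda\cup\cP_\tau(\rho).
\]
\end{thm}

Theorem~\ref{t:finite} relies on the next result, which needs no
symmetry. If $v$ is bounded from below, then $\ph$ is bounded, $H_\tau$
is similar to $\Delta$, and the result reduces to $p$-independence as
in \cite{St}.

\begin{thm}\label{t:growth}
Let $M$ be complete with Ricci curvature bounded from below and with
subexponential covering growth. Then for all $p\in[1,\infty]$
\[
\si(\Delta_p)=\si(H_\tau).
\]
\end{thm}

\section{Preliminaries}\label{s:pre}

Boundary components may be orbifolds. They are finitely covered by
manifolds, and sections are understood as invariant sections on the
cover. The definitions of $W$, $\ph$ and $H_t$ and the lemmas of this
section apply to them without change.

\subsection{Consequences of subexponential covering growth}
We fix a maximal $1$-separated set $Y\subseteq M$.

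\begin{lemma}\label{l:growth}
Let $M$ have subexponential covering growth and let $\eps>0$.
\begin{itemize}
\item[(a)] $\sup_{x\in M}\sum_{y\in Y}e^{-\eps d(x,y)}<\infty$.
\item[(b)] There are $R>0$ and Lipschitz functions $\chi_y$, $y\in Y$,
vanishing outside $B_R(y)$, with $\sum_y\chi_y^2=1$ and
$\sum_y|\nabla\chi_y|^2\le\eps^2$.
\end{itemize}
\end{lemma}
\begin{proof}
For (a) sum over annuli of width one and use the growth bound with
$\eps/2$. For (b) let $\delta=\eps/2$. Choose $R$ such that
$e^{-\delta R}\le e^{-\delta}/2$ and
$e^{-2\delta R}\#(Y\cap B_R(x))\le e^{-2\delta}/4$ for all $x$. Put
\[
f_y=\big(e^{-\delta d(\cdot,y)}-e^{-\delta R}\big)_+,\qquad
F^2=\sum_yf_y^2 .
\]
Every point is within distance one of $Y$, so $F^2\ge e^{-2\delta}/4$.
Almost everywhere $|\nabla f_y|\le\delta(f_y+e^{-\delta R})1_{B_R(y)}$,
and hence $\sum_y|\nabla f_y|^2\le4\delta^2F^2$. The functions
$\chi_y=f_y/F$ satisfy
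$\sum_y|\nabla\chi_y|^2\le F^{-2}\sum_y|\nabla f_y|^2\le\eps^2$.
\end{proof}

\subsection{Twisted forms}
For $\lm\in\C$ let $\cE_t(u,g)=Q_t(u,g)-\lm\langle u,g\rangle$. Let
$A_t=A_t(\lm):W\to W^*$ be the corresponding map into the antidual,
whose norm we denote by $\|\cdot\|_*$. As for any closed sectorial
form, $\lm\notin\si(H_t)$ if and only if $A_t(\lm)$ is bijective. Since
$\Re Q_t(u,u)\ge\|\nabla u\|_2^2-C\|u\|_2^2$, there is $C_0=C_0(\lm)$
with
\begin{equation}\label{e:garding}
\|u\|_W\le C_0\big(\|A_tu\|_*+\|u\|_2\big),\qquad u\in W.
\end{equation}

\begin{lemma}\label{l:local}
Let $M$ have subexponential covering growth and fix $t$ and $\lm$.
Suppose there is $C_1$ with the following property: for every $R$
there is a compact set $\cK_R$ such that
\[
\|u\|_W\le C_1\|A_tu\|_*
\]
whenever $u\in W$ vanishes outside a ball $B_R(x)$ with $x\notin\cK_R$.
Then $A_t$ has finite dimensional kernel and closed range.
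\end{lemma}
\begin{proof}
Let $\eps\le1$ and take $R$ and $\chi_y$ from
Lemma~\ref{l:growth}(b). Let $g_y\in W$ be a finite family with
$\sum\|g_y\|_W^2\le1$. Then $\|\sum\chi_yg_y\|_W\le2$. By the Leibniz
rule
\[
|\cE_t(\chi_yu,g_y)-\cE_t(u,\chi_yg_y)|\le
C\int|\nabla\chi_y|\,(|u|+|\nabla u|)(|g_y|+|\nabla g_y|).
\]
We sum over $y$, apply the Cauchy-Schwarz inequality and take the
supremum over $(g_y)$. This gives
\[
\Big(\sum_y\|A_t\chi_yu\|_*^2\Big)^{1/2}
\le2\|A_tu\|_*+C\eps\|u\|_W .
\]
On the other hand $\|u\|_W^2\le\sum_y\|\chi_yu\|_W^2$. Apply the
hypothesis to $\chi_yu$ for $y\notin\cK_R$ and \eqref{e:garding} for
$y\in\cK_R$. If $\cK$ is the closed $R$-neighborhood of $\cK_R$, we get
\[
\|u\|_W\le C\big(\|A_tu\|_*+\eps\|u\|_W+\|1_{\cK}u\|_2\big)
\]
with $C$ independent of $\eps$ and $R$. For small $\eps$ the middle
term can be absorbed. The map $u\mapsto1_\cK u$ from $W$ to $L^2$ is
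compact, and the claim follows.
\end{proof}

For $t\ge t'$ the function $e^{-(t-t')\ph}$ is bounded and Lipschitz,
and
\begin{equation}\label{e:shift}
\cE_t(e^{-(t-t')\ph}u,g)=\cE_{t'}(u,e^{-(t-t')\ph}g),\qquad u,g\in W.
\end{equation}
So multiplication by this function embeds $\ker A_{t'}$ into
$\ker A_t$.

\begin{lemma}\label{l:index}
Suppose that $A_t(\lm)$ has finite dimensional kernel and closed range
for all $|t|\le\tau$, and that $\lm\notin\Lambda$. Then
$\lm\notin\si(H_t)$ for all $|t|\le\tau$.
\end{lemma}
\begin{proof}
Let $k(t)=\dim\ker A_t(\lm)$. The adjoint of $A_t(\lm)$ is
$A_{-t}(\bar\lm)$, whose kernel is the complex conjugate of
$\ker A_{-t}(\lm)$. So $A_t$ is a Fredholm operator of index
$k(t)-k(-t)$. Since $t\mapsto A_t$ is norm continuous, the index does
not depend on $t$, and it vanishes at $t=0$. By \eqref{e:shift} the
function $k$ is nondecreasing. Being even, it is constant on
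$[-\tau,\tau]$. Finally $k(0)=0$, as $\lm\notin\Lambda$.
\end{proof}

\subsection{Parabolic regions}

\begin{lemma}\label{l:parabola}
If $\zeta\in\C^k$ and $|\Re\zeta|\le\tau r$, then
$r^2-\sum_j\zeta_j^2\in\cP_\tau(r)$. In particular,
\[
\cP_\tau(r)+\cP_\tau(r')\subseteq\cP_\tau\big(\sqrt{r^2+r'^2}\big),
\qquad \cP_\tau(r)+[0,\infty)=\cP_\tau(r).
\]
\end{lemma}
\begin{proof}
If $z^2=\sum\zeta_j^2$, then
$2(\Re z)^2=|z^2|+\Re z^2\le\sum(|\zeta_j|^2+\Re\zeta_j^2)
=2|\Re\zeta|^2$. The inclusion is the case $k=2$, and
$\cP_\tau(0)=[0,\infty)$.
\end{proof}

\subsection{Reduction theory}
Let $\Gm$ be a lattice. For a rational parabolic subgroup $P$ let
$\fa_P(h)$ be the set of $\xi\in\fa_P$ on which all roots in
$\mathfrak n_P$ exceed $h$. We use the following facts.
\begin{itemize}
\item[(R1)] The map $(n,\xi,z)\mapsto ne^{\xi}z$ identifies
$N_P\times\fa_P\times X_P$ with $X$. The projection to the Riemannian
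product $\fa_P\times X_P$ is a Riemannian submersion, and the volume
element is $e^{-2\rho_P(\xi)}dn\,d\xi\,dz$. For $N_P$-invariant
sections $w=w(\xi,z)$,
\[
\Delta(e^{\rho_P(\xi)}w)=e^{\rho_P(\xi)}
\big(\Delta^{\fa}+|\rho_P|^2+\Delta^P\big)w,
\]
where $\Delta^\fa\ge0$ is the Euclidean Laplacian on $\fa_P$.
\item[(R2)] For bounded $\Omega\subseteq X_P$ and large $h$, the set
$N_P\times\fa_P(h)\times\Omega$ meets its translate by $\gamma\in\Gm$
only if $\gamma\in\Gm_P$.
\item[(R3)] There is a finite set $\mathcal F$ of proper rational
parabolic subgroups with the following property. Every sequence in $M$
tending to infinity has a subsequence which, for some $P\in\mathcal F$,
lifts to points $(n_j,\xi_j,z_j)$ with $(z_j)$ bounded and
$\xi_j\in\fa_P(j)$.
\item[(R4)] A $1$-separated subset of a ball of radius $r$ in $M$ has
at most $C(1+r)^k$ points, where $k$ is the $\Q$-rank.
\item[(R5)] For $P\ne G$ the space $M_P$ again satisfies (R1)--(R5),
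with $L_P$ in place of $G$ and with smaller $\Q$-rank. Its proper
rational parabolic subgroups correspond to the rational
$P'\subsetneq P$. The boundary component for $P'$ is $M_{P'}$, and the
half sum $\rho^P_{P'}$ satisfies
$|\rho_{P'}|^2=|\rho_P|^2+|\rho^P_{P'}|^2$.
\end{itemize}
For arithmetic groups see \cite{Bo} and \cite[Sections~III.1,
III.2]{BJ}. The formula in (R1) is the usual expression for the
Casimir operator modulo $\mathfrak n_P$, and (R2) is the separation
property of Siegel sets. For (R3), cover $M$ by finitely many Siegel
sets and pass to a subsequence along which each simple root is bounded
or tends to infinity; the bounded ones determine $P$. Statement (R4)
holds since each of these Siegel sets lies at bounded distance from a
Euclidean cone and is mapped quasi-isometrically into $M$
\cite{Ji,Le}. For lattices in rank one, (R1)--(R5) follow from the
decomposition into a compact part and cusps \cite{GR}, the $\Q$-rank
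being $0$ or $1$. All statements pass to products and to subgroups of
finite index, so they hold for every lattice.

\section{Proof for subexponential covering growth}\label{s:growth}

We prove Theorem~\ref{t:growth}. Let $p\in[1,2]$. Choose a Borel
partition $(U_y)_{y\in Y}$ of $M$ with
$B_{1/2}(y)\subseteq U_y\subseteq B_1(y)$, and let
$m(y)=\vol U_y\asymp v(y)$. For $q\in[1,\infty]$ put
\[
|f|_{q,y}=m(y)^{\frac1p-\frac1q}\|f\|_{L^q(U_y)} .
\]
This is nondecreasing in $q$. For $q<\infty$ let $F_q$ be the space of
sections with norm $(\sum_y|f|_{q,y}^q)^{1/q}<\infty$. Then $F_p=L^p$.
Since $m^{2/p-1}\asymp e^{-2\tau\ph}$, multiplication by
$e^{-\tau\ph}$ is an isomorphism from $F_2$ onto $L^2$.

A linear map $S$, defined on bounded sections with compact support, is
said to have \emph{type} $(q,r)$ if there are $C,\eps>0$ such that
\[
|Sf|_{r,x}\le Ce^{-\eps d(x,y)}|f|_{q,y}
\qquad\text{for $x,y\in Y$ and $f$ vanishing outside $U_y$.}
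\]
By Lemma~\ref{l:growth}(a), such a map extends cell by cell to all $f$
with $\sup_y|f|_{q,y}<\infty$. By the same lemma, a map of type $(q,r)$
followed by one of type $(r,s)$ has type $(q,s)$, and a map of type
$(q,q)$ is bounded on $F_q$.

\begin{lemma}\label{l:type}
Let $a>0$ be large, $T=(\Delta+a)^{-1}$ and $N>\frac12\dim M$ an
integer. Then $T$ has type $(q,q)$ and $T^N$ has type $(q,r)$ for all
$q,r\in[1,\infty]$.
\end{lemma}
\begin{proof}
Let $n=\dim M$ and $d=d(x,y)$. By the Li-Yau estimate \cite{LY} and
domination, the kernel of $e^{-s\Delta}$ satisfies
\[
|k_s(x,y)|\le C\big(\vol B_{\sqrt s}(x)\vol B_{\sqrt s}(y)\big)^{-1/2}
e^{-d^2/(5s)+Cs}.
\]
We have $\vol B_{\sqrt s}(x)\ge C^{-1}\min(1,s^{n/2})v(x)$, and
$d^2/(10s)\ge\beta d-\frac52\beta^2s$ for every $\beta$. With
\eqref{e:BG} this gives
\[
|k_s(x,y)|\le C(1+s^{-n/2})\,v(y)^{-1}e^{-(c+1)d}\,e^{-d^2/(10s)+Cs}.
\]
Integrate against $s^{N-1}e^{-as}$ with $a>C$. The kernel of $T^N$ is
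then bounded by $Cv(y)^{-1}e^{-(c+1)d}$. Since
$(m(x)/m(y))^{1/p}\le Ce^{cd}$, the operator $T^N$ has type
$(1,\infty)$, and so it has every type. The kernel of $T$ obeys the
same bound for $d\ge1$, which takes care of cells whose centers are at
least $3$ apart. For the remaining pairs $m(x)\asymp m(y)$, and we use
that $T$ is bounded on $L^q$.
\end{proof}

\begin{lemma}\label{l:indep}
The nonzero spectrum of $T$ on $F_q$ does not depend on
$q\in[1,\infty)$.
\end{lemma}
\begin{proof}
Let $\mu\ne0$ and suppose that $T-\mu$ has a bounded inverse $S$ on
$F_q$. Let $\psi:Y\to\R$ be bounded and $\delta$-Lipschitz, and regard
it as a function on $M$ which is constant on the cells. By the Schur
test and Lemmas~\ref{l:type} and~\ref{l:growth}(a), for small $\delta$,
\[
\|e^{\psi}Te^{-\psi}-T\|_{F_q\to F_q}\le
C\sup_{x\in Y}\sum_{y\in Y}(e^{\delta d(x,y)}-1)e^{-\eps d(x,y)}
\le C\delta .
\]
So there is $\delta>0$ with $\|e^\psi Se^{-\psi}\|\le2\|S\|$ for all
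such $\psi$. The choice $\psi=\delta\min(d(\cdot,y),d(x,y))$ shows that
$S$ has type $(q,q)$. Now,
\[
S=-\sum_{j=0}^{2N-1}\mu^{-j-1}T^j+\mu^{-2N}T^NST^N .
\]
By Lemma~\ref{l:type} the right hand side has type $(r,r)$ for every
$r$. Hence $S$ extends to a bounded operator on $F_r$, $r<\infty$. The
identities $S(T-\mu)=(T-\mu)S=I$ hold on bounded sections with compact
support, and so they hold on $F_r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:growth}]
Take $a$ so large that $Q_\tau+a$ is coercive. On $F_p=L^p$ the
operator $T$ is $(\Delta_p+a)^{-1}$. If $f$ is bounded with compact
support, then \eqref{e:shift} with $t'=0$ and $\lm=-a$ yields
\[
(H_\tau+a)^{-1}e^{-\tau\ph}f=e^{-\tau\ph}Tf .
\]
So $T$ on $F_2$ is similar to $(H_\tau+a)^{-1}$ on $L^2$. By
Lemma~\ref{l:indep} the two resolvents have the same nonzero spectrum,
and the spectral mapping theorem for resolvents gives the claim.
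\end{proof}

The next lemma is the argument of \cite[Section~5]{BHK} with the
inclusions reversed.

\begin{lemma}\label{l:nested}
If $\vol M<\infty$ and $1\le p\le q\le2$, then
$\si(\Delta_q)\subseteq\si(\Delta_p)$.
\end{lemma}
\begin{proof}
Let $T-\mu$ be invertible on $L^p$ with inverse $S$. By duality it is
invertible on $L^{p^*}$. Since $L^{p^*}\subseteq L^p$, the inverse on
$L^{p^*}$ is the restriction of $S$. By the Riesz-Thorin theorem $S$ is
bounded on $L^q\subseteq L^p$, where it inverts $T-\mu$.
\end{proof}

\section{Proof for finite volume}\label{s:finite}

In this section $M$ is a quotient by a lattice or one of its boundary
components. By (R4) it has subexponential covering growth.

Fix a proper rational parabolic subgroup $P$. Let $Z=\fa_P\times M_P$
with the product metric and let $\pi:\Gm_P\bs X\to Z$ be the
projection. Its fibers are compact. Let $\ph_P$ be the volume weight
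of $M_P$ and let $H^P_t$ be the twisted operators of $M_P$. We regard
\[
\ph'(\xi,z)=\rho_P(\xi)+\ph_P(z)
\]
as a Lipschitz function on $Z$ and on $\Gm_P\bs X$. Let $\cE'_t$ be the
form on $\Gm_P\bs X$ defined like $\cE_t$, with $\ph'$ in place of
$\ph$. For a bounded open set $\Omega\subseteq X_P$ let
$D=D(\Omega,h)$ be the image of $N_P\times\fa_P(h)\times\Omega$ in
$\Gm_P\bs X$. This is an open union of fibers of $\pi$.

The \emph{constant term} of a section $u$ over $\Gm_P\bs X$ is
\[
u_P(g)=\int_{(\Gm\cap N_P)\bs N_P}u(ng)\,dn,
\]
with total mass one. The group $N_P$ preserves the metric, the
connection, $V$ and $\ph'$. Therefore $\|u_P\|_W\le\|u\|_W$ and
\begin{equation}\label{e:orth}
\cE'_t(u,g_P)=\cE'_t(u_P,g_P)=\cE'_t(u_P,g).
\end{equation}

\begin{lemma}\label{l:cusp}
There is $C$, depending only on $M$ and $P$, such that for every
$\Omega$ and every $\delta>0$ the following holds for large $h$.
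\begin{itemize}
\item[(a)] $D$ is mapped injectively into $M$.
\item[(b)] $\|u-u_P\|_2\le\delta\|u\|_W$ for $u$ with compact support
in $D$.
\item[(c)] $|\ph-\ph'|\le C$ on $D$.
\end{itemize}
\end{lemma}
\begin{proof}
Statement (a) is (R2). Let $l=e^\xi l_0$, where $\xi\in\fa_P(h)$,
$h\ge0$, and $l_0\in L_P$ represents a point of $\Omega$. The map
$\Ad(l^{-1})$ has norm at most $C_\Omega e^{-h}$ on $\mathfrak n_P$. The
derivative of $n\mapsto u(nl)$ along the left invariant field
$\nu\in\mathfrak n_P$ is the derivative of $u$ along $\Ad(l^{-1})\nu$.
So it is bounded by $C_\Omega e^{-h}|\nu|(|\nabla u|+|u|)$. We apply the
Poincar\'e inequality on the fixed compact manifold
$(\Gm\cap N_P)\bs N_P$ and integrate over $Z$. This proves (b).

By the same estimate, the fibers of $\pi$ in $D$ have diameter less
than $1/2$ for large $h$. Since $\pi$ is induced by a Riemannian
submersion, balls in $\Gm_P\bs X$ about points $x\in D$ satisfy
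\[
\pi^{-1}B_{1/2}(\pi x)\subseteq B_1(x)\subseteq\pi^{-1}B_1(\pi x).
\]
By (a), applied to the $1$-neighborhood of $\Omega$, the ball $B_1(x)$
has volume $v(x)$ for large $h$. Let $\pi x=(\xi,z)$. By (R1) and local
volume doubling on $M_P$, both outer sets have volume
$\asymp e^{-2\rho_P(\xi)}e^{-2\ph_P(z)}$, with constants independent of
$\Omega$ and $h$. This proves (c).
\end{proof}

From now on $h$ is so large that the lemma applies, and we view $D$ as
a subset of $M$. The function $\theta=e^{t(\ph-\ph')}$, its inverse and
their gradients are bounded on $D$, uniformly in $\Omega$ and $h$. For
$u,g$ with compact support in $D$,
\begin{equation}\label{e:gauge}
\cE_t(u,g)=\cE'_t(\theta u,\theta^{-1}g).
\end{equation}

Next we describe $\cE_t'$ on $N_P$-invariant sections. For a section
$w$ over $Z$ let $Jw=c_Pe^{\rho_P(\xi)}w\circ\pi$. By (R1) the constant
$c_P$ can be chosen such that $J$ is unitary onto the invariant $L^2$
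sections, and $J$ carries the form of
$\Delta^\fa+|\rho_P|^2+\Delta^P$ to $Q$. In particular
$\|Jw\|_W\asymp\|w\|_W$. Define $B_t:W(Z)\to W(Z)^*$ by
\[
(B_tw)(g)=\cE'_t(Jw,Jg).
\]
This operator commutes with translations in $\xi$. The Fourier
transform in $\xi$ turns it into the family
\begin{equation}\label{e:symbol}
H_t^P+s_t(\eta)-\lm,\qquad
s_t(\eta)=|\rho_P|^2-(t\rho_P+i\eta)\cdot(t\rho_P+i\eta),
\quad\eta\in\fa_P^*,
\end{equation}
understood in the form sense, where the dot product is bilinear.

\begin{lemma}\label{l:upper}
Suppose $\lm-s_t(\eta)\notin\si(H^P_t)$ for all $\eta$. Then there is
$C_P$ such that for every $\Omega$ and all large $h$
\[
\|u\|_W\le C_P\|A_tu\|_*
\]
whenever $u$ has compact support and the closed $1$-neighborhood of
$\pi(\operatorname{supp}u)$ lies in $\pi(D)$.
\end{lemma}
\begin{proof}
Under the Fourier transform, $\|w\|_W^2$ becomes the integral of
$\|\hat w(\eta)\|_W^2+|\eta|^2\|\hat w(\eta)\|_2^2$. With respect to
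these norms and their duals, the inverses of the operators
\eqref{e:symbol} are uniformly bounded. For large $\eta$ this follows
from coercivity, since $\Re s_t(\eta)\ge|\eta|^2$. For bounded $\eta$
it follows from the hypothesis and continuity. So $B_t$ is invertible.

Write $(\theta u)_P=Jw$. There is $g$ with $\|g\|_W=1$ and
$\|w\|_W\le C|(B_tw)(g)|$. Let $\chi$ be a $1$-Lipschitz cutoff on $Z$
which equals one on $\pi(\operatorname{supp}u)$ and vanishes outside
the $1$-neighborhood of this set. By \eqref{e:orth} and
\eqref{e:gauge},
\[
(B_tw)(g)=(B_tw)(\chi g)=\cE'_t(\theta u,J(\chi g))
=\cE_t(u,\theta J(\chi g)).
\]
Hence $\|(\theta u)_P\|_2\le C\|A_tu\|_*$. With
Lemma~\ref{l:cusp}(b) we obtain
\[
\|u\|_2\le C\|\theta u\|_2\le C\|A_tu\|_*+C\delta\|u\|_W,
\]
where $C$ does not depend on $\Omega$, $h$ or $\delta$. Insert this
into \eqref{e:garding} and choose $\delta$ small.
\end{proof}

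\begin{lemma}\label{l:lower}
Let $t\in[0,1]$, $\nu\in\Lambda_P$ and $\eta\in\fa_P^*$. Then
$\nu+s_t(\eta)\in\si(H_t)$.
\end{lemma}
\begin{proof}
Let $\lm=\nu+s_t(\eta)$. By \eqref{e:shift} on $M_P$ there is $f\ne0$
with $H^P_tf=\nu f$. Take $0\ne\chi\in C_c^\infty(\fa_P)$ and let
$w(\xi,z)=e^{i\eta(\xi)}\chi(\xi/L)f(z)$. By \eqref{e:symbol},
$\|B_tw\|_*/\|w\|_W\to0$ as $L\to\infty$. So, by density, for every
$\delta>0$ there is $w\ne0$ with compact support and
$\|B_tw\|_*\le\delta\|w\|_W$.

Choose $\Omega$ and then $h$, and translate $w$ in $\xi$, such that the
closed $1$-neighborhood of its support lies in $\pi(D)$. Let $\chi'$ be
a $1$-Lipschitz cutoff on $Z$ which equals one on the support of $w$
and vanishes outside this neighborhood. Put $u=\theta^{-1}Jw$. For
$g\in W(M)$ let $g'=\theta^{-1}(\chi'\circ\pi)g$. By \eqref{e:gauge}
and \eqref{e:orth},
\[
\cE_t(u,g)=\cE'_t(Jw,g')=(B_tw)(J^{-1}g'_P).
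\]
Thus $\|A_tu\|_*\le C\delta\|u\|_W$ with $C$ independent of $\delta$,
and $A_t$ is not invertible.
\end{proof}

Let $\Sigma_\tau=\bigcup_{P\ne G}(\Lambda_P+\cP_\tau(|\rho_P|))$.

\begin{pro}\label{p:upper}
For $|t|\le\tau$ we have $\si(H_t)\subseteq\Lambda\cup\Sigma_\tau$.
\end{pro}
\begin{proof}
We use induction on the $\Q$-rank. Let
$\lm\notin\Lambda\cup\Sigma_\tau$ and $|t|\le\tau$. For $P\ne G$ the
induction hypothesis and (R5) give
\[
\si(H^P_t)\subseteq\Lambda_P\cup\bigcup_{P'\subsetneq P}
\big(\Lambda_{P'}+\cP_\tau(|\rho^P_{P'}|)\big).
\]
By Lemma~\ref{l:parabola} we have $s_t(\eta)\in\cP_\tau(|\rho_P|)$. The
same lemma and $|\rho_{P'}|^2=|\rho_P|^2+|\rho_{P'}^P|^2$ then yield
$\si(H^P_t)+s_t(\eta)\subseteq\Sigma_\tau$. So Lemma~\ref{l:upper}
applies to every $P\neq G$.

We claim that the hypothesis of Lemma~\ref{l:local} holds with
$C_1=\max_{P\in\mathcal F}C_P$. If $M$ is compact, in particular in
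$\Q$-rank zero, there is nothing to show. Otherwise, suppose that the
claim fails for some $R$. Then there are $x_j\to\infty$ and sections
$u_j$ vanishing outside $B_R(x_j)$ with $\|u_j\|_W>C_1\|A_tu_j\|_*$. Pass
to a subsequence and choose $P$ and $(n_j,\xi_j,z_j)$ as in (R3). Let
$\Omega$ be a bounded open set containing all balls $B_{R+2}(z_j)$. For
any $h$ and all large $j$, the closed ball of radius $R+1$ about
$(\xi_j,z_j)$ in $Z$ lies in $\pi(D(\Omega,h))$. This contradicts
Lemma~\ref{l:upper}.

So $A_t$ has finite dimensional kernel and closed range for all
$|t|\le\tau$, and Lemma~\ref{l:index} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:finite}]
Let $p\in[1,2]$. Theorem~\ref{t:growth} and Proposition~\ref{p:upper}
give $\si(\Delta_p)\subseteq\Lambda\cup\Sigma_\tau$.

Conversely, let $t\in[0,\tau]$ and define $q\in[p,2]$ by $2/q-1=t$. By
Theorem~\ref{t:growth} and Lemma~\ref{l:nested},
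\[
\si(H_t)=\si(\Delta_q)\subseteq\si(\Delta_p).
\]
For $t=0$ this shows $\Lambda\subseteq\si(\Delta_p)$. Now apply
Lemma~\ref{l:lower} with $\eta$ parallel to $\rho_P$. We find that
$\nu+|\rho_P|^2-z^2\in\si(\Delta_p)$ for $\nu\in\Lambda_P$ and
$\Re z=t|\rho_P|$. As $t$ runs through $[0,\tau]$, these points fill
$\Lambda_P+\cP_\tau(|\rho_P|)$.

In the scalar case $0\in\Lambda_P\subseteq[0,\infty)$, because $M_P$
has finite volume. So $\Lambda_P+\cP_\tau(|\rho_P|)=\cP_\tau(|\rho_P|)$
by Lemma~\ref{l:parabola}.
\end{proof}

\section{Proof for geometrically finite groups}\label{s:gf}

Let $X$ and $\Gm$ be as in Theorem~\ref{t:gf} and let $p\in[1,2]$. Now
the covering growth is exponential, so Theorem~\ref{t:growth} is not
available. Instead we apply exponential weights directly in a Schur
test, one weight for the cusps and one for the region far from $\cC$.

We recall some facts about $X$, see \cite{He,LR}. Spheres of radius
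$r$ have area at most $Ce^{2\rho r}$. Let $b$ be a Busemann function
with $b(o)=0$, decreasing towards its center at infinity. The mean of
$e^{-(\rho+z)b}$ over the sphere of radius $r$ about $o$ is the
spherical function $\omega_z(r)$. It satisfies
$\Delta\omega_z=(\rho^2-z^2)\omega_z$ and
\begin{equation}\label{e:sph}
|\omega_z(r)|+|\omega_z'(r)|\le C(1+|z|)(1+r)e^{(|\Re z|-\rho)r}.
\end{equation}
The $L^2$ spectrum of $X$ is $[\rho^2,\infty)$. For $\Re z>0$ the
operator $\Delta-(\rho^2-z^2)$ has a radial, locally integrable
fundamental solution $g_z$, smooth away from the origin, with
\begin{equation}\label{e:green}
|g_z(r)|+|g_z'(r)|\le C_ze^{-(\rho+\Re z)r},\qquad r\ge1 .
\end{equation}

We identify functions on $M$ with invariant functions on $X$, and let
$I_Rf(x)$ be the integral of $f$ over the ball $B_R(x)\subseteq X$.

\begin{lemma}\label{l:schur}
There is $C$ such that for every $R\ge1$ there is a compact set
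$\cK\subseteq M$ with
\[
\|1_{M\setminus\cK}I_R\|_{L^q\to L^q}\le CR^2e^{(1+\tau)\rho R}
\qquad\text{for all }q\in[p,p^*].
\]
\end{lemma}
\begin{proof}
Consider the invariant functions $\psi_1=d(\cdot,\cC)$ and
$\psi_2=-\dep$, and let $O_i(h)=\{|\psi_i|>h\}$. We claim that for
large $h$ and $x\in O_i(h)$ there is a Busemann function $b$ with
$b(x)=0$ and
\begin{equation}\label{e:bus}
\psi_i(y)-\psi_i(x)\ge b(y)-1,\qquad y\in B_R(x).
\end{equation}
For $i=2$ and $h>R$ the ball lies in one of the horoballs, on which
$\psi_2$ is a Busemann function. For $i=1$ let $x_0,y_0\in\cC$ be the
points nearest to $x,y$. Since the curvature is negative, the
projection onto $\cC$ contracts exponentially in the distance from
$\cC$. So $d(x_0,y_0)\le1$ for large $h$. Let $b$ belong to the ray from
$x$ through $x_0$. Then $b(x_0)=-\psi_1(x)$ and
\[
\psi_1(y)\ge d(y,x_0)-1\ge b(y)-b(x_0)-1,
\]
which is \eqref{e:bus}.

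Let $|\alpha-\rho|\le\tau\rho$, so that $\alpha\ge0$. By \eqref{e:bus}
and \eqref{e:sph},
\begin{equation}\label{e:test}
\int_{B_R(x)}e^{\alpha(\psi_i(x)-\psi_i(y))}dy\le
m_R:=CR^2e^{(1+\tau)\rho R},\qquad x\in O_i(h).
\end{equation}
Let $1<q<\infty$. H\"older's inequality and \eqref{e:test} with
$\alpha=2\rho/q$ give
\[
|I_Rf(x)|^q\le m_R^{q-1}\int_{B_R(x)}
e^{\frac{2\rho}{q^*}(\psi_i(y)-\psi_i(x))}|f(y)|^q\,dy .
\]
Integrate over $x\in\Gm\bs O_i(h+R)$ and exchange the order of
integration. Only points $y\in O_i(h)$ contribute, so \eqref{e:test}
applies at $y$ with $\alpha=2\rho/q^*$. Hence $1_{O_i(h+R)}I_R$ has norm
at most $m_R$ on $L^q(M)$. The exponents $q=1,\infty$ occur only for
$\tau=1$, and then the volume of $B_R$ gives the bound.

A point outside $O_1(h+R)\cup O_2(h+R)$ is within distance $h+R$ of a
point of $\cC$ of depth at most $2(h+R)$. So these points form a
compact subset $\cK$ of $M$.
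\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:gf}]
Let $\lm\notin\cP_\tau(\rho)$, so $\lm=\rho^2-z^2$ with
$\Re z>\tau\rho$. Cut off $g_z$ smoothly between the radii $R-1$ and
$R$, and let $B$ be convolution with the resulting kernel. It is
bounded on every $L^q(M)$, and on smooth functions
\[
(\Delta-\lm)B=B(\Delta-\lm)=I-S .
\]
Here $S$ is convolution with a smooth kernel, and
$|Sf|\le Ce^{-(\rho+\Re z)R}I_R|f|$ by \eqref{e:green}. By
Lemma~\ref{l:schur} we can choose $R$ and $\cK$ such that
$S_1=1_{M\setminus\cK}S$ has norm at most $1/2$ on $L^q$ for all
$q\in[p,p^*]$. The operator $S_0=1_\cK S$ is compact on $L^p$, and it
maps each $L^q$ to bounded functions with compact support.

Let $f\in L^q$, $q\in[p,p^*]$, solve $\Delta f=\lm f$ in the sense of
distributions. Then $f$ is smooth and $f=Sf$. Hence
$f=\sum_{j\ge0}S_1^jS_0f$ lies in $L^r$ for every $r\in[p,p^*]$. So the
space of solutions does not depend on $q$, and it equals the $L^2$
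eigenspace of $\lm$.

The operator $B$ preserves $C_c^\infty(M)$. By density it maps $L^p$
into the domain of $\Delta_p$, and $(\Delta_p-\lm)B=I-S$. Since $I-S$
is a Fredholm operator, $\Delta_p-\lm$ has closed range. Its kernel
consists of solutions in $L^p$, and the annihilator of its range
consists of solutions in $L^{p^*}$. Thus $\lm\notin\si(\Delta_p)$ if
$\lm\notin\Lambda$. If $\lm\in\Lambda$, then an eigenfunction lies in
$L^p\cap L^2$ and so $\lm\in\si(\Delta_p)$.

It remains to show $\cP_\tau(\rho)\subseteq\si(\Delta_p)$, which is
standard. As the volume is infinite, $\Gm$ has a nonempty domain of
discontinuity at infinity \cite{Bow}. So $M$ contains arbitrarily large
balls isometric to balls of $X$, and compactly supported approximate
eigenfunctions on $X$ can be moved to $M$. For $p=2$ they exist for all
$\lm\ge\rho^2$. For $p<2$ and $|\Re z|<\tau\rho$, the functions
$\omega_z$ and $\omega_z'$ lie in $L^{p^*}(X)$ and tend to zero at
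infinity, by \eqref{e:sph}. Cutting off $\omega_z$ gives approximate
eigenfunctions in $L^{p^*}$. Hence $\si(\Delta_{p^*})$ contains the
interior of $\cP_\tau(\rho)$, and it is closed.
\end{proof}

\section{Shape of the spectrum and examples}\label{s:shape}

In this section $M$ is noncompact and has finite volume. For
$\tau,r>0$,
\[
\cP_\tau(r)=\Big\{x+iy\;\Big|\;
x\ge(1-\tau^2)r^2+\frac{y^2}{4\tau^2r^2}\Big\}.
\]

\begin{cor}
In the scalar case the following holds.
\begin{itemize}
\item[(a)] $\si(\Delta_1)=\cP_1(r)$, where $r=\max_P|\rho_P|$.
\item[(b)] Let $1<p<2$. The open ray $\arg\lm=\arcsin\tau$ meets
$\si(\Delta_p)$ exactly in the points of modulus
$2\sqrt{1-\tau^2}\,|\rho_P|^2$, $P\ne G$. In particular,
$\si(\Delta_p)$ determines the set of numbers $|\rho_P|$.
\item[(c)] If $1<p<2$ and the $\Q$-rank is at least two, then
$\si(\Delta_p)$ is not the union of a convex set and a subset of $\R$.
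\end{itemize}
\end{cor}
\begin{proof}
For $\tau=1$ the regions increase with $r$ and contain $[0,\infty)$,
which gives (a). For $0<\tau<1$, the inequality of arithmetic and
geometric means shows that $x\ge|y|\sqrt{1-\tau^2}/\tau$ on
$\cP_\tau(r)$. Equality holds only for $x=2(1-\tau^2)r^2$,
$|y|=2\tau\sqrt{1-\tau^2}\,r^2$. This gives (b). In the situation of (c)
there are proper rational $P'\subsetneq P$, and $|\rho_{P'}|>|\rho_P|$
by (R5). So the ray in (b) meets the spectrum in a finite set with at
least two points.
\end{proof}

\begin{eg}
Let $\Gm$ be a torsion free subgroup of finite index in $SL_n(\Z)$, and
let the metric on $X$ come from the trace form. The proper rational
parabolic subgroups have block sizes $n=n_1+\dots+n_k$ with $k\ge2$, and
\[
|\rho_P|^2=\tfrac1{12}\big(n^3-n_1^3-\dots-n_k^3\big).
\]
For $n=3$ we obtain, in the scalar case,
\[
\si(\Delta_p)=\Lambda\cup\cP_\tau\big(\sqrt{3/2}\big)
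\cup\cP_\tau\big(\sqrt2\big).
\]
\end{eg}

\begin{eg}
Let $M$ be a hyperbolic manifold of dimension $n+1$ and curvature $-1$
whose cusps have tori as cross sections. Consider $k$-forms with
$1\le k\le n$. Then $|\rho_P|=n/2$, the group $L_P$ is $SO(n)$ and $M_P$
is a point. The restriction of $\vartheta$ is the sum of the exterior
powers of $\R^n$ of degrees $j=k-1,k$, on which the Casimir operator is
$j(n-j)$. Hence the $L^p$ spectrum of the Hodge Laplacian is
\[
\Lambda\cup\bigcup_{j=k-1,k}
\Big\{\big(\tfrac n2-j\big)^2-z^2\;\Big|\;
|\Re z|\le\tfrac{\tau n}2\Big\}.
\]
\end{eg}

\end{document}
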